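\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\gt}{\tilde{g}}
\newcommand{\nabt}{\tilde{\nabla}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rmt}{\widetilde{\operatorname{Rm}}}
\newcommand{\Rct}{\widetilde{\operatorname{Rc}}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Dc}{\mathcal{D}}

\title[Uniqueness beyond the scale-invariant rate]{Uniqueness for the Ricci flow beyond the scale-invariant curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a complete Ricci flow with curvature $O(t^{-2+\epsilon}(1+r)^2)$ agrees with any other complete solution having the same initial data, provided the scalar curvature of the second obeys the same upper bound wherever the first is collapsed. No curvature bound is imposed on the second solution elsewhere. In particular, the curvature of a complete solution cannot become unbounded instantaneously while its scalar curvature stays bounded above. The theorem holds under general integral conditions on the growth rates, and the second solution may live on a larger manifold. In that generality, the exponent $-2$ and the condition on the spatial growth are optimal.
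\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g_0)$ be a complete Riemannian manifold of dimension $n\geq 2$. If $g_0$ has bounded curvature, then the Ricci flow
\begin{equation}\label{eq:rf}
 \partial_t g=-2\Rc(g),\qquad g(0)=g_0,
\end{equation}
has a complete solution of bounded curvature for a short time, and only one, by the work of Hamilton \cite{Hamilton}, Shi \cite{Shi}, and Chen--Zhu \cite{ChenZhu}. On surfaces, Topping \cite{ToppingUniq} has shown that completeness alone ensures uniqueness. Whether it does so in higher dimensions is not known.

Several results weaken the curvature assumption. Kotschwar \cite{KEnergy} allowed quadratic growth in space for solutions uniformly equivalent to $g_0$. In \cite{KPersistence}, he proved that two complete solutions $g(t)$ and $\gt(t)$ of \eqref{eq:rf} coincide if
\begin{equation}\label{eq:kot}
 |\Rc(g)|\leq Kt^{\sigma-1},\qquad |\Rm(\gt)|\leq Kt^{\sigma-1},\qquad \sigma\in(0,1),
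\end{equation}
and asked what happens at the scale-invariant rate $\sigma=0$. Lee \cite{Lee} proved uniqueness at that rate when the full curvature tensors of both solutions are bounded by $K/t$. Recently, Huang and Peng \cite{HP1,HP2} extended Perelman's pseudolocality theorem to arbitrary complete solutions. Combining this with Lee's theorem, they obtained short-time uniqueness among all complete solutions when $g_0$ has Ricci curvature bounded below and uniformly positive injectivity radius. See \cite{Chen,ChengZhang} for earlier results of that type, and \cite{FLS} for singular initial data, which we do not consider.

\subsection{Methods of proof}
The arguments of \cite{ChenZhu,Lee} fix a gauge by means of the harmonic map heat flow. Those of \cite{KEnergy,KPersistence} apply an $L^2$-estimate to a prolonged system for the difference of the solutions. Where the curvature is of size $\Lambda^2$, this difference can grow at the rate $\Lambda^2$, and the bound $K/t$ is what keeps the total growth polynomial.

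We estimate instead how fast a difference can \emph{travel}. Its speed is at most $C\Lambda$, so it cannot arrive from infinity unless $\Lambda$ itself fails to be integrable. To prove this, we use a prolonged system as in \cite{KBackward,KEnergy}, but estimate it pointwise, with an exponential weight, on a shrinking ball. Continuity arguments on shrinking domains appear in \cite{Hochard,SimonTopping,Lee}, and our use of a short parabolic neighborhood is in the spirit of the semi-local maximum principle of \cite{BamlerKleiner}.

\subsection{A uniqueness class}
Manifolds are connected, a solution is \emph{complete} if all of its time-slices are, and $R$ denotes scalar curvature. Let $a:(0,T]\to(0,\infty)$ be nonincreasing and $b:[0,\infty)\to(0,\infty)$ nondecreasing. We assume that both are continuous and that
\begin{equation}\label{eq:ab}
 \int_0^T a(t)\,dt<\infty,\qquad \int_0^\infty\frac{dr}{b(r)}=\infty.
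\end{equation}
The condition on $b$ is the one in T\"acklind's uniqueness theorem for the heat equation \cite{Tacklind}. Following Topping \cite{ToppingCusp}, we allow the second solution to be defined on a larger manifold $N$. The main case is $N=M$.

\begin{theorem}\label{thm:main}
Let $\gt(t)$ be a smooth complete solution to the Ricci flow on $M\times[0,T]$. Fix $x_0\in M$, put $\Lambda(x,t)=a(t)\,b(d_{\gt(t)}(x_0,x))$, and suppose that
\begin{equation}\label{eq:ref}
 |\Rm(\gt)|_{\gt}\leq\Lambda^2\quad\text{on } M\times(0,T].
\end{equation}
Let $N$ contain $M$ as an open subset, and let $g(t)$ be a smooth complete solution on $N\times(0,T]$ with $g(t)\to\gt(0)$ in $C^\infty_{\rm loc}(M)$ as $t\searrow0$. Suppose that, at each $(x,t)\in M\times(0,T]$,
\begin{equation}\label{eq:thin}
 R_{g(t)}(x)\leq\Lambda^2(x,t)\qquad\text{or}\qquad \inj_{\gt(t)}(x)\geq\Lambda^{-1}(x,t).
\end{equation}
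Then $N=M$ and $g(t)=\gt(t)$ for all $t\in(0,T]$.
\end{theorem}

With $a=\sqrt K\,t^{(\sigma-1)/2}$ and $b=1$, the theorem extends the range in \eqref{eq:kot} from $\sigma>0$ to $\sigma>-1$, and replaces the bound on $\Rc(g)$ by an upper bound on $R(g)$. It thus contains the theorems of Kotschwar \cite{KPersistence} and Lee \cite{Lee}. One may also take $b=1+r$ or $b=(1+r)\log(2+r)$.

When the second alternative in \eqref{eq:thin} holds everywhere, no curvature bound on $g$ is required. For example, a complete solution with $|\Rm|\leq K/t$ and $\inj\geq\sqrt{t/K}$ is the only complete solution with its initial data. If $N=M$, we may lift to the universal cover, so the injectivity radius may be measured there.

The theorem also strengthens the persistence statement in \cite{KPersistence}; compare \cite{KMW,HP1}.

\begin{corollary}\label{cor:persist}
Let $g(t)$ be a smooth complete solution on $M\times[0,T]$ with $|\Rm(g(0))|\leq K_0$. Suppose that either
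\begin{enumerate}
\item[(i)] $R\leq Kt^{\sigma-1}$ for some $K>0$ and $\sigma\in(-1,1]$, or
\item[(ii)] $\inj_{g(0)}(x)\geq 1/b(d_{g(0)}(x_0,x))$ for all $x$, with $b$ as in \eqref{eq:ab}.
\end{enumerate}
Then $g(t)$ has uniformly bounded curvature on $[0,\min\{T,c(n)/K_0\}]$.
\end{corollary}
\begin{proof}
On this interval, Shi's solution $\gt(t)$ from $g(0)$ has bounded curvature and satisfies $\frac14g(0)\leq\gt(t)\leq4g(0)$. In case (i), Theorem \ref{thm:main} applies directly. In case (ii), volume comparison and \cite{CGT} give $\inj_{\gt(t)}\geq c\min\{1,\inj_{g(0)}\}$, so it applies with $a$ constant and $b(2r)$ in place of $b(r)$. In both cases $g=\gt$.
\end{proof}

In Section \ref{ssec:sharp} we show that Theorem \ref{thm:main} fails for $a=C/t$, and for every $b$ with $\int^\infty dr/b<\infty$. The same examples show that \eqref{eq:thin} cannot be omitted. They have $N\neq M$. We have not been able to decide whether \eqref{eq:thin} can be omitted when $N=M$, even for $\gt$ of bounded curvature, nor whether \eqref{eq:ab} is necessary in that case.

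\section{Preliminaries}
Write $\Box=\partial_t-\Delta_{g(t)}$. Besides Shi's local derivative estimates \cite{Shi} and the injectivity radius estimate of \cite{CGT}, we use the following results.

\begin{enumerate}
\item[(A)] \cite[Lemma 8.3]{Perelman} Let $g(t)$ be complete on a compact time interval. If $|\Rm|\leq\lambda^2$ on the $g(t)$-balls of radius $1/\lambda$ about $x_0$ and $x$, then $\partial_td_{g(t)}(x_0,x)\geq-4n\lambda$. Moreover, for some $C_0$ depending on the solution, $\Box d_{g(t)}(x_0,\cdot)\geq-C_0$ in the barrier sense outside the unit ball about $x_0$.

\item[(B)] \cite[Corollary 2.3, Theorem 3.1]{Chen} A complete solution on $(0,T]$ has $R\geq-n/(2t)$. If a complete solution on $[0,T]$ has $|\Rm(g(0))|\leq r^{-2}$ on $B_{g(0)}(p,r)$, and $|\Rm|\leq K/t$ on $B_{g(t)}(p,r)$ for all $t$, then $|\Rm|(p,t)\leq C(n,K)r^{-2}$.

\item[(C)] There are $\rho,\iota\in(0,1/2)$, depending only on $n$, with the following property. If $B(p,1)$ is relatively compact and $|\Rm|\leq1$ on it, then $B(p,\rho)$ has a Riemannian covering with injectivity radius at least $\iota$ at all points over $B(p,\rho/2)$.

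For complete metrics of bounded curvature, this follows from \cite[Theorem 1.3]{CFG} and \cite{CGT}. The local case reduces to that one, since a conformal change makes the metric on $B(p,1)$ complete, with $|\Rm|\leq C(n)$, without altering it on $B(p,1/2)$ \cite[Corollaire IV.1.2]{Hochard}.
\end{enumerate}
For a compactly supported Lipschitz function $\varphi$ and $\tau>0$, set
\[
 \Wc(\varphi,\tau)=\int\Big(4\tau|\nabla\varphi|^2-\varphi^2\log\varphi^2-\big(n+\tfrac n2\log4\pi\tau\big)\varphi^2\Big)\,d\mu .
\]
\begin{enumerate}
\item[(D)] \cite[Theorem 1.1]{HP2} There is $\delta_0=\delta_0(n)>0$ with the following property. Let $g(t)$ be any smooth complete solution on $[0,T]$. Suppose that, with respect to $g(0)$,
\[
 \Wc(\varphi,\tau)+\tau\int R\varphi^2\,d\mu\geq-\delta_0^2
\]
for all $\tau\in(0,T]$ and all nonnegative $\varphi\in C_c^\infty(B_{g(0)}(p,\sqrt\tau/\delta_0))$ with $\int\varphi^2\,d\mu=1$. Then $|\Rm|(p,t)\leq1/t$ on $(0,T]$.
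\end{enumerate}
The recent preprint result (D) is needed only for the second alternative in \eqref{eq:thin}.

Note also that, for a smooth family of complete metrics, the sets $\{(x,t): d_{g(t)}(x_0,x)\leq r\}$ are compact over compact time intervals. Indeed, $B_{g(t)}(x_0,r)\subset B_{g(t')}(x_0,2r)$ for $t$ near $t'$.

The next two lemmas are known; see \cite{Chen,HP1}. We include the short proofs.

\begin{lemma}\label{lem:mp}
Let $g(t)$ be a complete solution on $N\times[0,T]$, and let $f$ be a smooth function with $\Box f\leq-cf^2$ for some $c>0$. If $f(\cdot,0)\leq K$, where $K\geq0$, then $f\leq K$.
\end{lemma}
\begin{proof}
Let $\chi=\phi(d_{g(t)}(x_0,\cdot)/k)$, where $k\geq1$ and $\phi$ is a nonincreasing cutoff with $\phi=1$ on $[0,1]$, $\phi=0$ on $[2,\infty)$, and $(\phi')^2\leq C\phi$. By (A), $\Box\chi+2|\nabla\chi|^2/\chi\leq C'/k$ in the barrier sense, with $C'$ independent of $k$. At a positive maximum of $\chi f$ with $t>0$, we have $0\leq-c\chi f^2+C'f/k$. Thus $\chi f\leq\max\{K,C'/(ck)\}$. Let $k\to\infty$.
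\end{proof}

\begin{lemma}\label{lem:lsi}
Given $K,\iota>0$, there is a function $\epsilon(\tau)$, tending to zero as $\tau\searrow 0$, with the following property. Suppose that, for every $x\in\operatorname{supp}\varphi$, the ball $B(x,\iota)$ is relatively compact, $|\Rm|\leq K$ on it, and $\inj(x)\geq\iota$. If $m=\int\varphi^2\,d\mu>0$ and $\tau\leq\tau_0(n,K,\iota)$, then
\[
 \Wc(\varphi,\tau)\geq-m\log m-\epsilon(\tau)m.
\]
\end{lemma}
\begin{proof}
By homogeneity we may take $m=1$. Choose Lipschitz functions $\chi_i$, supported in balls of radius $\tau^{1/4}$ centered in $\operatorname{supp}\varphi$, such that $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\leq C\tau^{-1/2}$ on $\operatorname{supp}\varphi$. Put $m_i=\int\chi_i^2\varphi^2\,d\mu$. The balls are $(1+C\sqrt\tau)$-bi-Lipschitz to Euclidean balls. Symmetrization and the Euclidean logarithmic Sobolev inequality therefore give $\Wc(\chi_i\varphi,\tau)\geq-m_i\log m_i-C\sqrt\tau\,m_i$. On the other hand,
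\[
 \sum_i\Wc(\chi_i\varphi,\tau)\leq\Wc(\varphi,\tau)+C\sqrt\tau-\sum_i\int\varphi^2\chi_i^2\log\chi_i^2\,d\mu,
\]
and the $i$th integral is at least $m_i\log m_i$ by Jensen's inequality.
\end{proof}

\section{Evolution equations}
Let $g$ and $\gt$ be two solutions. Regard their curvatures $\Rm$ and $\Rmt$ as $(3,1)$-tensors, and define
\[
 h=g-\gt,\quad A=\nabla-\nabt,\quad S=\Rm-\Rmt,\quad P=\nabla\Rm-\nabt\Rmt.
\]
With norms taken with respect to $\gt(t)$, put
\[
 E_\lambda=|h|+\lambda^{-1}|A|+\lambda^{-2}|S|+\lambda^{-3}|P|,\qquad E=E_1.
\]
Thus $E_\lambda$ is the quantity $E$ for the solutions parabolically rescaled by $\lambda^2$.

\begin{lemma}\label{lem:step}
Let $\tau\in(0,1]$, and let $g$ and $\gt$ be solutions on $B\times[-\tau,0]$, where the ball $B=B_{\gt(0)}(x,1)$ is relatively compact. Suppose that
\[
 |\nabla^k\Rm|_g+|\nabt^k\Rmt|\leq K\qquad(k=0,1,2),
\]
and that $|h|\leq1/2$ and $|A|\leq1$ at $t=-\tau$. Then there is $C=C(n,K)$ such that $E\leq C$ on $B\times[-\tau,0]$ and
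\begin{equation}\label{eq:step}
 E(x,0)\leq C\sup_BE(\cdot,-\tau)+C\sqrt\tau\sup_{B\times[-\tau,0]}E .
\end{equation}
\end{lemma}
\begin{proof}
The metrics $g(t)$ and $\gt(t)$ are uniformly equivalent. We have $\partial_th=-2(\Rc-\Rct)$ and $\partial_tA=g^{-1}*\nabla\Rc-\gt^{-1}*\nabt\Rct$, with the same contractions in both terms. Hence
\[
 |\partial_th|+|\partial_tA|\leq C(|h|+|S|+|P|)\leq C.
\]
This shows that $E\leq C$, and that $|h|$ and $|A|$ at $(x,0)$ are bounded by the right side of \eqref{eq:step}.

Let $Z$ be $\Rm$ or $\nabla\Rm$. Then $\partial_tZ=\Delta Z+F$, where $F$ is a universal polynomial in $g$, $g^{-1}$, $\Rm$, and $\nabla\Rm$. The difference $X=Z-\tilde Z$ therefore satisfies
\begin{equation}\label{eq:X}
 \partial_tX-\tilde\Delta X=\nabt_iU^i+V,
\end{equation}
where
\begin{align*}
 U^i&=(g^{ij}-\gt^{ij})\nabla_jZ+\gt^{ij}(\nabla_j-\nabt_j)Z,\\
 V&=(\nabla_i-\nabt_i)(g^{ij}\nabla_jZ)+F-\tilde F.
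\end{align*}
Since $Z$ and $\nabla Z$ are bounded, $|U|+|V|\leq CE$.

Pull everything back by the exponential map of $\gt(0)$ at $x$, to a ball $\{|y|<r_0(n,K)\}\subset\RR^n$ on which that map is an immersion. No bound on the injectivity radius is needed for this. By \cite[Section 4]{HamiltonCompactness} and the flow equation, $\gt_{ij}$ and $\gt^{ij}$ are bounded in $C^2$, and
\[
 |\gt^{ij}-\delta^{ij}|\leq C(|y|^2+|t|).
\]
Write \eqref{eq:X} in coordinates and use the product rule to move all derivatives off $X$. Each component $f$ of $X$ then satisfies
\[
 \partial_tf-\Delta_0f=\partial_i\partial_j\big((\gt^{ij}-\delta^{ij})f\big)+\partial_iY^i+Y,\qquad |Y^i|+|Y|\leq CE,
\]
where $\Delta_0$ is the Euclidean Laplacian.

Let $\Phi=\zeta(y)(4\pi|t|)^{-n/2}e^{-|y|^2/4|t|}$, where $\zeta$ is a fixed cutoff supported in $\{|y|<r_0\}$ and equal to one near the origin. Then $\int\Phi\,dy\leq1$, and
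\[
 \int\Big(|(\partial_t+\Delta_0)\Phi|+|t|^{1/2}|\partial\Phi|+(|y|^2+|t|)|\partial^2\Phi|\Big)\,dy\leq C.
\]
Integration by parts gives
\[
 \Big|\frac{d}{dt}\int f\Phi\,dy\Big|\leq C|t|^{-1/2}\sup_{B\times[-\tau,0]}E.
\]
Since $\int f\Phi\,dy\to f(0,0)$ as $t\nearrow0$, integrating in time bounds $|S|$ and $|P|$ at $(x,0)$ by the right side of \eqref{eq:step}.
\end{proof}

\section{A local curvature estimate}
To apply Lemma \ref{lem:step} at the edge of the region where $g$ is close to $\gt$, we need to control the curvature of $g$ there for a short time.

\begin{proposition}\label{prop:reg}
For each $K\geq1$ there are $\delta,C>0$, depending only on $n$ and $K$, with the following property. Let $g(t)$ be a complete solution on $N\times[0,T]$, where $T\leq\delta$. Suppose that $R\geq-K$ everywhere and that $|\Rm(g(0))|\leq K$ on $B=B_{g(0)}(p,1/4)$. If
\[
 \text{\rm(a)}\ \ \vol_{g(0)}(B)\geq1/K\qquad\text{or}\qquad\text{\rm(b)}\ \ R\leq K\ \text{ on } B\times[0,T],
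\]
then $|\Rm|(p,t)\leq C$ for all $t\in[0,T]$.
\end{proposition}

Case (a) is a consequence of the theorem of Huang and Peng. Case (b) permits arbitrary collapsing. Its proof uses the heat equation to build a cutoff, as Bamler and Zhang do in \cite{BamlerZhang} (see also \cite[Lemma 3.1]{HP2}). It then plays the reduced volume against the logarithmic Sobolev inequality, as in Cheng and Zhang \cite{ChengZhang}. The cutoff allows us to carry out this second step in an incomplete local cover.

\begin{proof}
By (B), it suffices to prove that $|\Rm|\leq C/t$ on $B_{g(t)}(p,c)$ for some $c=c(n,K)>0$.

In case (a), volume comparison and \cite{CGT} bound $\inj_{g(0)}$ from below on $B_{g(0)}(p,1/20)$. For small $\delta$, Lemma \ref{lem:lsi} verifies the hypothesis of (D) at each point of $B_{g(0)}(p,1/40)$, so $|\Rm|\leq1/t$ on this ball. By the shrinking balls lemma \cite[Corollary 3.3]{SimonTopping}, the ball contains $B_{g(t)}(p,1/80)$ if $\delta$ is small.

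In case (b), we rescale so that the hypotheses hold with $K=1$ on the unit ball about $p$. Let $B'=B_{g(0)}(p,\rho)$, let $\pi:\hat B\to B'$ be the covering from (C), and let $B''$ be the closure of $B_{g(0)}(p,\rho/4)$.

\smallskip\noindent\emph{Step 1: a cutoff.}
By \cite[Theorem 6.33]{CheegerColding}, there is a smooth $u_0:N\to[0,1]$, supported in $B''$, with $u_0(p)=1$ and $|\nabla u_0|+|\Delta u_0|\leq C$. Exhaustion by Dirichlet problems yields a smooth solution $0\leq u\leq1$ of $\Box u=0$ with $u(0)=u_0$. We have
\[
 \Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad\Box\Delta u=2\langle\Rc,\nabla^2u\rangle,\qquad\Box R=2|\Rc|^2.
\]
Hence $G=(10+u^2)|\nabla u|^2$ and $f_\pm=G\pm\Delta u-R$ satisfy
\begin{align*}
 \Box G&\leq-2|\nabla u|^4-20|\nabla^2u|^2+8|\nabla u|^2|\nabla^2u|\leq-|\nabla u|^4-4|\nabla^2u|^2,\\
 \Box f_\pm&\leq-|\nabla u|^4-3|\nabla^2u|^2-|\Rc|^2\leq-c(n)f_\pm^2.
\end{align*}
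Both are bounded above initially, because $R\geq-1$. Lemma \ref{lem:mp} gives $|\nabla u|\leq C$ and $|\Delta u|\leq R+C$ on $N$. In particular,
\begin{equation}\label{eq:u}
 |\nabla u|+|\partial_tu|\leq C\quad\text{on }B'\times[0,T].
\end{equation}
For small $\delta$, we thus have $u(p,t)\geq7/8$, and $u<1/4$ on $B'\setminus B''$. So a curve in space-time which starts over $B''$, and along which $u\geq1/4$, remains over $B''$. It follows that $B_{g(t)}(p,c)\subset B''\cap\{u\geq3/4\}$ for some $c(n)>0$. It is now enough to prove that, for small $\delta$,
\begin{equation}\label{eq:goal}
 t\,(u-1/2)_+^2\,|\Rm|\leq1\quad\text{on }B''\times[0,T].
\end{equation}

Suppose that this fails for a sequence of solutions with $\delta\to0$. We suppress the index and write $o(1)$ for quantities tending to zero along the sequence. Let $(x_1,t_1)$ maximize the left side of \eqref{eq:goal}, and put $Q=|\Rm|(x_1,t_1)$ and $u_1=u(x_1,t_1)$. Then
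\[
 Q^{-1}\leq t_1\leq\delta,\qquad Q^{-1/2}\leq\sqrt\delta\,(u_1-1/2).
\]
By \eqref{eq:u}, we have $u-1/2\geq(u_1-1/2)/2$ and $t\geq t_1/2$, and hence
\begin{equation}\label{eq:pick}
 |\Rm|\leq8Q,\quad\text{on }B_{g(t_1)}(x_1,Q^{-1/2})\times[t_1-\tfrac12Q^{-1},t_1].
\end{equation}

\smallskip\noindent\emph{Step 2: reduced distance in the cover.}
Lift the flow to $\hat B$ and fix $\hat x_1\in\pi^{-1}(x_1)$. For $\tau\leq t_1$ and $\gamma:[0,\tau]\to\hat B$ with $\gamma(0)=\hat x_1$, let
\[
 \Lc(\gamma)=\int_0^\tau\sqrt s\,\big(R+|\dot\gamma|^2\big)_{g(t_1-s)}\,ds,\qquad \ell(y,\tau)=\frac{1}{2\sqrt\tau}\inf_{\gamma(\tau)=y}\Lc(\gamma).
\]
Since $|R|\leq1$, we have $\ell\geq-\tau/3$ and $\ell(\hat x_1,\tau)\leq\tau/3$. If $\Lc(\gamma)\leq4$, the Cauchy--Schwarz inequality gives $\int_0^\tau|\dot\gamma|\,ds\leq4\delta^{1/4}$. By \eqref{eq:u}, $u\geq1/4$ along $\pi\circ\gamma$, so $\gamma$ stays over $B''$. For each solution in the sequence, the metrics $g(t)$ are uniformly equivalent on the compact set $B''$. All such curves therefore lie in one compact subset of $\hat B$.

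Consequently, points with $2\sqrt\tau\,\ell<4$ are reached by minimizing $\Lc$-geodesics. The following facts, whose proofs involve only neighborhoods of these geodesics, then hold on that open set (\cite[Section 7]{Perelman}; see \cite{KleinerLott,Ye} for details). First, $\ell(\cdot,\tau)$ is locally Lipschitz and, in the sense of distributions,
\begin{equation}\label{eq:ell}
 2\Delta\ell-|\nabla\ell|^2+R+\frac{\ell-n}{\tau}\leq0 .
\end{equation}
Second, let $\gamma_v$ be the $\Lc$-geodesic with $\sqrt s\,\dot\gamma_v\to v$ as $s\searrow0$, and let $J(v,\tau)$ be the Jacobian of $v\mapsto\gamma_v(\tau)$. Then
\[
 j(v,\tau)=(4\pi\tau)^{-n/2}\exp\Big(-\frac{\Lc(\gamma_v|_{[0,\tau]})}{2\sqrt\tau}\Big)J(v,\tau)
\]
is nonincreasing in $\tau$ as long as $\gamma_v$ minimizes, and it tends to $\pi^{-n/2}e^{-|v|^2}$ as $\tau\searrow0$.

\smallskip\noindent\emph{Step 3: the reduced volume is almost one.}
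Take $\tau=t_1$, so that the metric is $\pi^*g(0)$. Put $\ell_0=\delta^{-1/2}$ and
\[
 w=(4\pi\tau)^{-n/4}e^{-\ell/2},\qquad\psi=\big(1-e^{(\ell-\ell_0)/2}\big)_+,\qquad\varphi=\psi w.
\]
The function $\varphi$ is nonzero and Lipschitz. Its support is compact and lies in $\{\ell\leq\ell_0\}$, where $2\sqrt\tau\,\ell\leq2$. On $\{\varphi>0\}$, it differs from $w$ by a constant. Testing \eqref{eq:ell} against $\tau w\varphi$ thus gives
\[
 \int\Big(4\tau|\nabla\varphi|^2+(\tau R+\ell-n)\psi w^2\Big)\,d\mu\leq0.
\]
Using $R\geq-1$ and $-\psi\log\psi\leq1-\psi$, we obtain
\begin{align*}
 \Wc(\varphi,\tau)&=\int\Big(4\tau|\nabla\varphi|^2+(\ell-n-2\log\psi)\psi^2w^2\Big)\,d\mu\\
 &\leq\int\Big(\psi(1-\psi)(n+2+\tau-\ell)+\tau\psi^2\Big)w^2\,d\mu .
\end{align*}
The first term in the last integrand is nonpositive where $\ell\geq n+3$. Elsewhere $1-\psi\leq Ce^{-\ell_0/2}$, and that term is at most $Ce^{-\ell_0/2}\psi^2$. Hence $\Wc(\varphi,\tau)\leq o(1)m$, where $m=\int\varphi^2\,d\mu$. By (C) and Lemma \ref{lem:lsi}, $m\geq1-o(1)$.

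Let $\Dc$ be the set of $v$ for which $\gamma_v$ minimizes on $[0,t_1]$ and ends in $\{\ell\leq\ell_0\}$. By the area formula and the monotonicity of $j$, for every $\tau'\in(0,t_1]$,
\begin{equation}\label{eq:rv}
 1-o(1)\leq m\leq\int_\Dc j(v,\tau')\,dv\leq\int_\Dc\pi^{-n/2}e^{-|v|^2}\,dv\leq1.
\end{equation}

\smallskip\noindent\emph{Step 4: the contradiction.}
Rescale by $Q$, translate $t_1$ to zero, and pull back by the exponential map of $g(t_1)$ at $x_1$. By \eqref{eq:pick} and Shi's estimates, a subsequence converges smoothly on a fixed ball in $\RR^n$, for times in $[-1/4,0]$. The limit has $|\Rm|=1$ at the origin at time zero. It has $R\equiv0$, since $Q\to\infty$, and so it is Ricci-flat and static.

Let $\Theta$ be the volume density of the limit in normal coordinates, and fix a small $\theta>0$. Smooth dependence for the $\Lc$-geodesic equation gives
\[
 j(v,\theta/Q)\to\pi^{-n/2}e^{-|v|^2}\,\Theta(2\sqrt\theta\,v)\quad\text{uniformly on }\{|v|\leq1\}.
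\]
By \eqref{eq:rv}, the Gaussian measure of $\RR^n\setminus\Dc$ tends to zero, as does the integral over $\Dc$ of the nonnegative function $\pi^{-n/2}e^{-|v|^2}-j(v,\theta/Q)$. Hence $\Theta\equiv1$ near the origin. By the equality case of Bishop's inequality, the limit is flat there. This contradiction proves \eqref{eq:goal}.
\end{proof}

\section{The continuity argument}
We now assume the hypotheses of Theorem \ref{thm:main}, rescaled so that $T=1$. The restriction of $g$ to $M$ extends smoothly to $M\times[0,1]$, with $g(0)=\gt(0)$. Write $r(x,t)=d_{\gt(t)}(x_0,x)$. The next lemma produces the shrinking ball, $\{s\geq0\}$, and the curvature scale $1/\lambda$ on it.

\begin{lemma}\label{lem:front}
Given $L\geq8n$ and $D>0$, there are $\lambda_0\geq1$ and a function $\lambda:[0,1]\to[1,\lambda_0]$, with $\lambda^{-2}$ nondecreasing and $1$-Lipschitz, such that the following hold. Put
\[
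 s(x,t)=D+L\int_t^1\lambda(t')\,dt'-r(x,t).
\]
\begin{enumerate}
\item[(i)] On $\{s\geq-30\}$ we have $|\Rmt|\leq\lambda^2$, and at each point of this set either $R_g\leq n^2\lambda^2$ or $\inj_{\gt}\geq1/\lambda$.
\item[(ii)] On the same set, $|\nabla^k\Rm|_g+|\nabt^k\Rmt|\leq\lambda_0^{k+2}$ for $k=0,1,2$.
\item[(iii)] If $\lambda(t)<\lambda_0$, then $t\lambda^2(t)\geq1$.
\item[(iv)] If $s(x,t_1)\geq-20$ and $t\leq t_1$, then $s(x,t)\geq s(x,t_1)+\frac L2\int_t^{t_1}\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:ab}, the solution of $\varrho'=-La(t)b(\varrho)$ with $\varrho(1)=D+2L+30$ is finite on all of $[0,1]$. The function $\nu(t)=a(t)b(\varrho(t))$ is nonincreasing, and $\Lambda\leq\nu$ on the compact set $\{r\leq\varrho\}$. Choose $\lambda_0\geq1$ so that the bounds in (ii) hold on this set.

Let $m=\nu^{-2}$ on $(0,1]$ and $m(0)=0$, and define
\[
 q(t)=\inf_{0\leq t'\leq t}\big(m(t')+t-t'\big).
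\]
Then $q$ is nondecreasing and $1$-Lipschitz, and $0<q(t)\leq\min\{t,m(t)\}$ for $t>0$. Moreover, $q'=1$ on the open set where $q<m$. Hence $q^{-1/2}\leq\nu+2(\sqrt q)'$ almost everywhere, and $\int_t^1q^{-1/2}\leq\int_t^1\nu+2$.

Put $\lambda=\min\{\lambda_0,q^{-1/2}\}$. The last inequality shows that $\{s\geq-30\}\subset\{r\leq\varrho\}$, which gives (ii). Statement (iii) follows from $q\leq t$. Statement (i) follows from (ii) when $\lambda(t)=\lambda_0$. At other times $\Lambda\leq\nu\leq\lambda$, and it follows from \eqref{eq:ref} and \eqref{eq:thin}.

Finally, where $s\geq-29$, (i) and (A) give $\partial_ts\leq-(L-4n)\lambda\leq-L\lambda/2$ for almost every $t$. Integrating backward in time gives (iv).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We will choose a small $\tau>0$, and then a large $L\geq\max\{8n,40/\tau\}$, both depending only on $n$. Below, $c$ and $C$ denote positive constants which depend only on $n$, and in particular not on $\tau$, $L$, or $D$. Fix $D>0$ and apply Lemma \ref{lem:front}. We claim that
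\begin{equation}\label{eq:claim}
 E_\lambda<\tfrac12e^{-\lambda s}\quad\text{on }\{s\geq0\}.
\end{equation}

The set $\{s\geq0\}$ is compact, and $E_\lambda=0$ at $t=0$. If \eqref{eq:claim} is false, it therefore fails at an earliest time $t_1>0$, at some point $x_1$. Rescale parabolically so that $\lambda(t_1)=1$, keeping the same notation. The products $\lambda s$ and $t\lambda^2$, the quantity $E_\lambda$, and the Lipschitz bound on $\lambda^{-2}$ are unchanged. Put $s_1=s(x_1,t_1)\geq0$ and $B_\rho=B_{\gt(t_1)}(x_1,\rho)$.

The ball $B_{20}$ had radius at most $20$ before the rescaling. Thus (iv) shows that (i) and (ii) apply on $B_{20}\times[0,t_1]$, and that
\begin{equation}\label{eq:depth}
 s\geq s_1-20+\tfrac L2(t_1-t)\quad\text{on }B_{20}\times[0,t_1].
\end{equation}
Let $I=[t_1-\theta,t_1]\cap[0,\infty)$, where $\theta=\theta(n)\leq1/2$. On $I$ we have $1\leq\lambda\leq\sqrt2$, so $E_\lambda\leq E\leq3E_\lambda$. If $\theta$ is small, then
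\[
 |\Rmt|\leq2,\qquad\tfrac12\gt(t_1)\leq\gt(t)\leq2\gt(t_1)\qquad\text{on }B_{20}\times I.
\]

Assume that $\tau\leq\theta/2$, and put $t_0=\max\{0,t_1-\tau\}$. Then
\begin{equation}\label{eq:past}
 E_\lambda\leq\tfrac12e^{20-L\tau/2}e^{-s_1}\leq\tfrac12\quad\text{on }B_{20},\ \text{ for }t\in I\text{ with }t\leq t_0.
\end{equation}
If $t_0=0$, this is trivial. Otherwise it follows from \eqref{eq:depth} and the choice of $t_1$.

Next we show that, for small $\tau$,
\begin{equation}\label{eq:derivs}
 |\nabla^k\Rm|_g+|\nabt^k\Rmt|\leq C\quad\text{on }B_1\times[t_0,t_1],\qquad k=0,1,2.
\end{equation}
If $\lambda(t_1)=\lambda_0$ before the rescaling, this is (ii). Otherwise $t_1\geq1$ by (iii), so $I=[t_1-\theta,t_1]$, and $R\geq-n$ on $N\times I$ by (B). By \eqref{eq:past}, we have $|\Rm|_g\leq C$ on $B_{20}\times[t_1-\theta,t_0]$, and $\frac14\gt(t_1)\leq g(t_0)\leq3\gt(t_1)$ on $B_{20}$. Hence, for $p\in B_3$,
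\[
 B_{\gt(t_1)}(p,1/8)\subset B_{g(t_0)}(p,1/4)\subset B_4 .
\]
By (i), there are two possibilities.
\begin{enumerate}
\item[(1)] We have $R_g\leq2n^2$ on all of $B_4\times[t_0,t_1]$.
\item[(2)] We have $\inj_{\gt}\geq1/\sqrt2$ at some point of this set. Then $\vol_{\gt(t_1)}(B_5)\geq c$. Since $B_5\subset B_{\gt(t_1)}(p,8)\subset B_{20}$, the Bishop--Gromov inequality gives $\vol_{g(t_0)}B_{g(t_0)}(p,1/4)\geq c$.
\end{enumerate}
In either case, Proposition \ref{prop:reg} applies at $p$ to the complete solution $g$ on $N\times[t_0,t_1]$, with $K=K(n)$, provided $\tau\leq\delta$. Thus $|\Rm|_g\leq C$ on $B_3\times I$, and $g(t)$ is uniformly equivalent to $\gt(t_1)$ there. As $t_0\geq t_1-\theta/2$, Shi's estimates for the two solutions give \eqref{eq:derivs}.

By \eqref{eq:past} and \eqref{eq:derivs}, Lemma \ref{lem:step} applies on $B_1\times[t_0,t_1]$. We have
\begin{equation}\label{eq:present}
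 E\leq Ce^{-s_1}\quad\text{on }B_1\times[t_0,t_1].
\end{equation}
For $s_1\geq20$, this follows from \eqref{eq:depth} and the choice of $t_1$. For $s_1<20$, it follows from the bound $E\leq C$ in the lemma. Substituting \eqref{eq:past} and \eqref{eq:present} into \eqref{eq:step}, we find that
\[
 \tfrac12e^{-s_1}\leq E(x_1,t_1)\leq C\big(e^{-L\tau/2}+\sqrt\tau\big)e^{-s_1}.
\]
This is impossible if $\tau$ is small enough and $L$ is then taken large enough. So \eqref{eq:claim} holds.

Return to the original scale. Since $\lambda\geq1$ and $s\geq D-r$, \eqref{eq:claim} gives $|h|(x,t)\leq e^{r(x,t)-D}$ whenever $D\geq r(x,t)$. Letting $D\to\infty$, we conclude that $g=\gt$ on $M\times[0,1]$. Finally, $M$ is an open subset of the connected manifold $N$ which is complete in the metric $g(1)$, so $M=N$. \qed

\subsection{Sharpness}\label{ssec:sharp}
The following examples are surfaces. Their products with $\RR^{n-2}$ give examples in every dimension.

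\begin{proposition}\label{prop:sharp}
The conclusion of Theorem \ref{thm:main} can fail, with $\gt$ of bounded curvature and all hypotheses other than \eqref{eq:ab} in force, in each of the following cases:
\begin{enumerate}
\item[(i)] $a=C/t$ and $b=1$;
\item[(ii)] $a$ is constant and $b$ is any prescribed positive, continuous, nondecreasing function with $\int_0^\infty dr/b<\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), let $g_0$ be the complete hyperbolic metric on the punctured disc $M$, and let $\gt(t)=(1+2t)g_0$. The contracting cusp flow of Topping \cite{ToppingCusp} is a complete solution $g(t)$ on the whole disc $N$ which converges to $g_0$ in $C^\infty_{\rm loc}(M)$. Topping and Yin \cite{TYCusp} proved that its curvature is $O(t^{-2})$.

For (ii), let $M=\RR\times S^1$ and $g_0=dx^2+f^2(x)\,d\vartheta^2$, where
\[
 f(x)=\int_\RR\frac{e^{-\sqrt{1+(x-y)^2}}}{b(|y|/2)}\,dy.
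\]
Here constants may depend on $b$. The function $f$ is integrable, $|f'|+|f''|\leq Cf$, and $f(x)\geq c/b(|x|/2)$. So $g_0$ is complete, with bounded curvature and finite area, and $f\to0$ at infinity. Let $\gt$ be Shi's solution, on an interval where $\frac14g_0\leq\gt\leq4g_0$, and take $x_0\in\{0\}\times S^1$. By \cite{CGT}, $\inj_{\gt(t)}\geq cf\geq c/b(r)$. Thus, for a large constant $a$, \eqref{eq:ref} and the second alternative of \eqref{eq:thin} hold everywhere. It remains to construct $g$.

The coordinate $\xi=\int dx/f$ identifies $M$ conformally with $S^2$ minus its poles, and $g_0=u_0g_{S^2}$ with $u_0=f^2\cosh^2\xi$. Since $d\log f/d\xi=f'\to0$, the function $u_0$ tends to infinity at the poles. We can therefore choose smooth positive functions $u_j$ on $S^2$ which increase to $u_0$ and equal $u_0$ on an exhaustion of $M$. The Ricci flows starting from $u_jg_{S^2}$ exist on a common interval $[0,T]$ \cite{Chow}, and they increase with $j$ by the maximum principle.

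Their conformal factors are uniformly bounded above on compact subsets of $M\times[0,T]$, by comparison with hyperbolic metrics on small discs. They are also uniformly bounded above on compact subsets of $S^2\times(0,T]$. This follows from the integrability of $u_0$ and the smoothing estimate \cite[Theorem 2.1]{TYMeasure}: a solution $u|dz|^2$ on $\{|z|<2\rho\}$ satisfies $u\leq Ct/\rho^2$ on $\{|z|<\rho\}$ once $2\pi t$ exceeds its initial area.

By parabolic regularity, the flows converge to a solution $g(t)$ on $S^2\times(0,T]$ which is smooth on $M\times[0,T]$ and satisfies $g(0)=g_0$. Here $N=S^2\neq M$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BamlerKleiner} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).
\bibitem{BamlerZhang} R. Bamler and Q. S. Zhang, \emph{Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).
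\bibitem{CheegerColding} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{CFG} J. Cheeger, K. Fukaya, and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).
\bibitem{CGT} J. Cheeger, M. Gromov, and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem{ChenZhu} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).
\bibitem{ChengZhang} L. Cheng and Y. Zhang, \emph{Pseudolocality and uniqueness of Ricci flow on almost Euclidean noncompact manifolds}, arXiv:2112.07818.
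\bibitem{Chow} B. Chow, \emph{The Ricci flow on the 2-sphere}, J. Differential Geom. 33 (1991).
\bibitem{FLS} L. Flower, M.-C. Lee, and F. Schulze, \emph{Uniqueness of Ricci flows from singular initial data}, arXiv:2611.06814.
\bibitem{Hamilton} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{HamiltonCompactness} R. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).
\bibitem{Hochard} R. Hochard, Ph.D. thesis, Universit\'e de Bordeaux, 2019.
\bibitem{HP1} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.
\bibitem{HP2} S. Huang and Z. Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.
\bibitem{KleinerLott} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).
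\bibitem{KBackward} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).
\bibitem{KEnergy} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014).
\bibitem{KPersistence} B. Kotschwar, \emph{Short-time persistence of bounded curvature under the Ricci flow}, arXiv:1507.08246.
\bibitem{KMW} B. Kotschwar, O. Munteanu, and J. Wang, \emph{A local curvature estimate for the Ricci flow}, J. Funct. Anal. 271 (2016).
\bibitem{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.
\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem{SimonTopping} M. Simon and P. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. 122 (2022).
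\bibitem{Tacklind} S. T\"acklind, \emph{Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees partielles du type parabolique}, Nova Acta Soc. Sci. Upsal. 10 (1936).
\bibitem{ToppingCusp} P. Topping, \emph{Uniqueness and nonuniqueness for Ricci flow on surfaces: reverse cusp singularities}, Int. Math. Res. Not. (2012).
\bibitem{ToppingUniq} P. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015).
\bibitem{TYCusp} P. Topping and H. Yin, \emph{Rate of curvature decay for the contracting cusp Ricci flow}, arXiv:1606.07877.
\bibitem{TYMeasure} P. Topping and H. Yin, \emph{Smoothing a measure on a Riemann surface using Ricci flow}, Ars Inven. Anal. (2024), Paper No. 4.
\bibitem{Ye} R. Ye, \emph{On the $l$-function and the reduced volume of Perelman I}, Trans. Amer. Math. Soc. 360 (2008).
\end{thebibliography}
\end{document}
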